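# The orbit equivalence problem for pseudo-Anosov flows is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that decides whether two Anosov or pseudo-Anosov flows on closed orientable 3-manifolds, given by Markov box decompositions, are orbit equivalent. The flows may have perfect fits, may be non-transitive, and may live on toroidal manifolds.

## 1. Introduction

Manifolds carrying flows are closed, connected, orientable and 3-dimensional. A *flow* means a topological pseudo-Anosov flow, with Anosov flows included. An *orbit equivalence* is a homeomorphism carrying oriented orbits to oriented orbits. A flow is given by a box decomposition (§3.1).

**Theorem A.** There is an algorithm that decides whether two given flows are orbit equivalent.

**Theorem B.** There is an algorithm that, given two flows and an isomorphism of the fundamental groups, decides whether the isomorphism is induced by an orbit equivalence.

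We give no complexity bound, and we do not treat non-orientable manifolds.

**Previous results.** Hall [Ha] formulated the orbit equivalence problem for box decompositions. He solved it for flows that have singular orbits and no perfect fits. Such flows are transitive and live on hyperbolic manifolds. Cruz Díaz [CD] solved the corresponding problem for Markov partitions of surface homeomorphisms. Iakovoglou [Ia1] classified transitive Anosov flows by non-canonical Markov data, and asked whether such data can be compared algorithmically.

Complete but infinite invariants are given in [BM1, BFM, BBM2]. For transitive flows on toroidal manifolds, Barthelmé and Paulet [BP] characterise when equivalent pieces glue to equivalent flows. Gabai–Li [GL] and, for Anosov flows, Bowden–Colin [BC] proved that a hyperbolic manifold carries finitely many flows. These results do not provide a decision procedure. To my knowledge, Theorem A is new even for Anosov flows on hyperbolic manifolds.

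**Method.** The starting point is the theorem of Barthelmé, Bonatti and Mann [BBM1] that a bifoliated plane can be reconstructed, uniquely and equivariantly, from the endpoints of a countable dense set of leaves. We use it, directly and through [BBM2], in two ways.

1. It makes the failure of an isomorphism visible in finitely many cyclic-order relations (§4).
2. It lets us construct self-equivalences of a flow by cutting and pasting its circle at infinity (§§5–6). We construct enough of them to reduce an infinite mapping class group to finitely many cases (§7).

Dehn twists were studied as self-equivalences of transitive flows in [BM1, BP]. The distinction between free and periodic Seifert pieces is due to Barbot and Fenley [BF]. The metric in §3.3 is a version of the one in [BMPZ].

## 2. Background

For a flow on $M$, let $G=\pi_1M$. Let $P$ be the orbit space, with foliations $F^s,F^u$ and circle at infinity $S$. Primes refer to a second flow.

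Given an isomorphism $\theta:G'\to G$, a *weak realization* is a $\theta$-equivariant homeomorphism $P'\to P$ preserving the pair of foliations. It is a *realization* if it sends stable leaves to stable leaves.

We use the following known facts. The book [BM2] is a general reference.

**(F1)** [Ba1, BM2] An isomorphism is induced by an orbit equivalence if and only if it is realized.

**(F2)** [Fe1, Fe2] A stable and an unstable leaf meet at most once. A polygon with four sides, alternately stable and unstable, bounds a rectangle. Point stabilizers are cyclic. Periodic leaves are dense, and each contains exactly one periodic point. A nontrivial element fixing a point contracts one of its leaves and expands the other. Hence leaves through distinct fixed points of an element $g\ne1$ are disjoint.

Two leaves of one foliation, together with the leaves separating them, form finitely many compact intervals in the leaf space. Consecutive intervals end in non-separated leaves.

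**(F3)** [Fe1, BF] The points fixed by nontrivial powers of $g\neq 1$, if there are any, are the vertices of a tree $\mathcal G(g)$ whose edges are lozenges. A *pivot* is the common corner of two lozenges sharing a side. Non-separated leaves are periodic, and their periodic points are joined in such a tree by a path containing a pivot.

A point inside a lozenge $L$ can be a corner of lozenges only in the two quadrants facing the corners of $L$ [BFM, Lemma 2.29]. In particular, no pivot or singular point lies inside a lozenge.

**(F4)** [Ba1, BF] The plane $P$ is trivial, skew, or non-$\mathbb R$-covered. It is trivial exactly when $G$ is virtually solvable, and then the flow is the suspension of a linear torus map.

The skew plane is the strip $\{x<y<x+1\}$. In this case the flow is transitive, $S$ consists of two lines and two points, and the stabilizer of either line acts minimally on it. A flow on a Seifert manifold is, up to finite covers, a geodesic flow.

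**(F5)** [BBM1, Corollary E] Choose a dense set of leaves in each of the four foliations of $P'$ and $P$. A homeomorphism $S'\to S$ matching the endpoint pairs of the chosen leaves extends uniquely to a homeomorphism preserving the pair of foliations.

**(F6)** [BBM2] Suppose $P$ is non-$\mathbb R$-covered. Then $G$ acts minimally on $S$. The leaves through non-corner periodic points are dense in each foliation. A nontrivial element fixing such a point fixes no point of $S$ other than endpoints of its rays.

If $P'$ is also non-$\mathbb R$-covered, every $\theta$-equivariant homeomorphism $S'\to S$ extends to a weak realization. This is proved by applying (F5) to the non-corner leaves.

**(F7)** [BM1, BFM] If both planes are skew, $\theta$ is weakly realized exactly when it matches the elements having fixed points.

**(F8)** [Ba2, Fe2, BF] Suppose $P$ is not trivial, and let $A\cong\mathbb Z^2$ be a subgroup of $G$. Then $A$ acts nontrivially by shifts on a bi-infinite path of lozenges in some tree $\mathcal G(a)$, $a\in A$. We call the union $C$ of its open lozenges and corners a *string*.

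The string is the projection of a properly embedded, $A$-cocompact plane $\Pi\subset\widetilde M$ made of lifted Birkhoff annuli. This plane contains the corner orbits and is crossed once by each orbit in a lozenge. The stable sides of a lozenge lie in the half of $\widetilde M\setminus\Pi$ from which its orbits come. The unstable sides lie in the other half.

Call $C$ *scalloped* if all consecutive lozenges share stable sides, or all share unstable sides. Then the lozenges and shared sides form a product region $\Omega$. This region is also filled by a second $A$-invariant string, whose shared sides lie in the other foliation. Its boundary consists of four bi-infinite families of leaf faces, two from each string. The families span four open arcs of $S$, separated by four points.

We also use standard algorithms. The word and membership problems in 3-manifold groups are solvable [AFW]. The JSJ decomposition, the Seifert invariants, and the finite sets of isometries between hyperbolic pieces are computable [Ku]. So are generators for the peripheral-preserving automorphism groups of hyperbolic 2-orbifold groups [DG].

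## 3. Computing in the orbit space

### 3.1 Boxes and codes

A *flow box* is an embedded cube $I^s\times I^u\times I^t$ adapted to the flow and its two foliations. A *box decomposition* covers $M$ by finitely many flow boxes with disjoint interiors, subject to the Markov condition: each rectangle in which a top overlaps a bottom spans the top in the $s$-direction and the bottom in the $u$-direction. Such decompositions come from Markov partitions, which always exist; see [Ha, Ia2].

The input is a triangulation of $M$ in which the boxes and their faces are labelled subcomplexes. It is promised to come from a flow.

Let $V$ be the free $G$-set of lifted boxes. Each $v\in V$ projects to a rectangle $R_v\subset P$. Write $v\to w$ when the top of $v$ overlaps the bottom of $w$. From the input we can read this relation, the order and orientation of the overlaps, and which boxes touch.

Write $R\prec R^*$ if every stable leaf meeting $R^*$ meets $R$, and every unstable leaf meeting $R$ meets $R^*$. Then $v\to w$ implies $R_v\prec R_w$.

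A *code* is a bi-infinite directed path $(v_i)$. We use the standard properties of Markov coding.

- The intersection $\bigcap R_{v_i}$ is one point, and the boxes $v_i$ cover consecutive arcs of its orbit.
- Every point of $R_v$ has a code through $v$.
- The future of a code determines a stable segment, and its past an unstable segment. Long finite paths determine uniformly thin bands.
- The sides of the $R_v$ lie on periodic leaves, and the crossing points of these leaves are dense.

Codes $(v_i)$ and $(w_j)$ are *synchronised* if there are nondecreasing surjections $i,j:\mathbb Z\to\mathbb Z$ such that $v_{i(k)}$ touches $w_{j(k)}$ for all $k$. Two codes of one point are synchronised.

**Lemma 1.** For rectangles $D$ and $R$, only finitely many $g\in G$ satisfy $D\subset gR$.

*Proof.* Lift $D,R$ to compact sections $\hat D,\hat R$ in $\widetilde M$, and cover $\hat R$ by $N$ boxes. Suppose there are infinitely many such $g$. The parts of $g\hat R$ over $D$ then leave every compact set. Along a subsequence they lie uniformly far in, say, the future of $\hat D$.

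An unstable segment of $D$ is therefore covered by $N$ rectangles $R_w$, each reached from a box meeting $\hat D$ by an arbitrarily long path. These rectangles meet the segment in arbitrarily short arcs, a contradiction. ∎

A *model* along $\theta:G'\to G$ is a $\theta$-equivariant family of rectangles $W_v\subset P$, indexed by $v\in V'$, such that:

- $v\to w$ implies $W_v\prec W_w$;
- if $v$ touches $w$, then $W_v\cap W_w\ne\emptyset$.

**Lemma 2.** In a model, $\bigcap W_{v_i}$ is one point for each code, and synchronised codes give the same point. The resulting map $h:P'\to P$ is continuous and equivariant. It sends $R_v$ into $W_v$, and sends leaves into leaves of the same type.

*Proof.* The stable leaves meeting all $W_{v_i}$, $i\ge0$, cut out a band of $W_{v_0}$ contained in all these rectangles. By Lemma 1 the band is a single segment. The same holds for the past, so the intersection is a point.

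Let two synchronised codes give points $y$ and $y^*$. Choose $z_k\in W_{v_{i(k)}}\cap W_{w_{j(k)}}$. For $k\ge0$, the leaf $F^s(z_k)$ meets both $W_{v_{i(0)}}$ and $W_{w_{j(0)}}$. Its unique intersection with $F^u(z_0)$ therefore lies in both rectangles. As $k\to\infty$, this point converges both to $F^s(y)\cap F^u(z_0)$ and to $F^s(y^*)\cap F^u(z_0)$. Thus $F^s(y)=F^s(y^*)$. Likewise $F^u(y)=F^u(y^*)$, so $y=y^*$.

The compact space of codes through $v$ maps continuously onto $R_v$ and continuously into $W_v$. So $h$ is continuous on $R_v$. Finitely many $R_v$ cover a neighbourhood of any point, so $h$ is continuous. Points on one stable or unstable segment of $R_v$ have codes with a common future or past, which gives the last claim. ∎

Taking $W_v=R_v$ shows that two codes name the same point if and only if they are synchronised.

### 3.2 Rational points

Call a point *rational* if both its leaves are periodic. Equivalently, it has a code that is eventually periodic modulo $G$ in both directions. Indeed, if its stable leaf is periodic, its future boxes fall into finitely many orbits of the leaf's stabilizer, so a finite stretch can be repeated. The past is similar.

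Rational points thus have finite descriptions. A rectangle or polygonal path is *rational* if its vertices are. Polygonal paths consist of leaf segments.

**Lemma 3.** The following are computable.

(a) Equality of rational points, the periodic points on their leaves, and the stabilizer of a periodic point.

(b) The complementary component of a periodic leaf containing a given rational point off that leaf.

(c) The cyclic order of three distinct stable rays based at periodic points.

One can also enumerate the rational rectangles, the true statements $p\in R$, $R\cap R^*\neq\emptyset$ and $R\prec R^*$ about rational objects, and the lozenges with periodic corners.

*Proof.* (a) Given two codes, use cyclic subgroup membership to find the finitely many $j$ such that $w_j$ touches $v_0$. The possible continuations of a synchronisation depend only on the phases of the two codes and the $G$-orbit of the current touching pair. There are finitely many such states, so the existence of a synchronisation is decidable.

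The periodic point on a leaf is obtained by extending a tail of the code periodically. If $g\ne1$ shifts a periodic code of $x$, every element fixing $x$ sends $v_0$ to a box touching some $v_i$. This leaves finitely many elements to test modulo $\langle g\rangle$.

We can now find a code through $v$ for any rational point of $R_v$. Comparing codes lexicographically compares coordinates in $R_v$. By searching, we can cover a rational segment, or a neighbourhood of a rational point, by finitely many rectangles in known relative position. So local directions and positions along leaves are computable.

(b) It suffices to locate one periodic stable leaf relative to another; unstable leaves are symmetric. A *link* between two such leaves is a rational path of one of two kinds:

- an unstable segment joining them;
- a path between their periodic points $x\neq x^*$, both fixed by some $g\ne1$, consisting of a segment of $F^u(x)$, a stable segment, and a segment of $F^u(x^*)$.

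By (F2), a link meets the two leaves only at its endpoints. It therefore locates each relative to the other.

Search for a chain of links between the given leaves such that, at each intermediate leaf, the two links enter different complementary components. The first link of any such chain gives the answer. A chain exists by (F2) and (F3): cover the intervals by links of the first kind, and join non-separated leaves by links of the second kind.

(c) By (b), intersections of rational segments with rational segments or rays are decidable. Shorten the three rays to make them disjoint. Search for an embedded rational tripod that meets them only at its feet, and read off the order of its legs.

For the last statement, rectangles are specified by their corners, using (F2). The three relations are witnessed by finitely many rational intersection points.

Two distinct fixed points of $g\ne1$ span a lozenge exactly when some stable leaf meets both their unstable leaves and some unstable leaf meets both their stable leaves. Indeed, if the path between them in $\mathcal G(g)$ has an interior vertex, one of the two leaves of that vertex separates them, and the corresponding condition fails. ∎

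### 3.3 Ladders

Let $d(p,q)$ be the least number of leaf segments in a path from $p$ to $q$. Weak realizations preserve $d$. For rational points, an upper bound on $d$ is found by searching for a path.

A *ladder* is a pair $(t,H)$, where $t\in G$ and $H$ is a complementary component of a periodic stable leaf $\ell$. We require an unstable leaf $m$ and a stable leaf $\ell_1\subset H$ such that:

- $\ell,m,\ell_1$ pass through three distinct fixed points of one nontrivial element;
- $m$ separates $\ell$ from $\ell_1$, and $\ell_1$ separates $\ell$ from $t\ell$;
- $\ell\cap tH=\emptyset$.

Ladders can be enumerated by Lemma 3. For a ladder, $\overline{tH}\subset H$, and no leaf meets two of the leaves $t^n\ell$. Hence the height $\beta(p)=\max\{n:p\in t^nH\}$ is finite and satisfies
$$\beta(tp)=\beta(p)+1,\qquad |\beta(p)-\beta(q)|\le d(p,q).$$
This has three consequences.

**(L1)** $d(p,t^np)\ge|n|$. In particular $t$ has no periodic point.

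**(L2)** Fix $x\in\ell$. Every $p$ lies within $d(p,tp)+1$ of some $t^nx$, because any path from $p$ to $tp$ meets some $t^n\ell$.

**(L3)** If $gH\cap H=\emptyset$, then $\beta(p)\le d(p,gp)$ for all $p$.

## 4. Proof of Theorem B

**Proposition 4.** One can enumerate all realizations, together with their isomorphisms and their values at periodic points.

*Proof.* Search for rational models along $\theta$ and $\theta^{-1}$. Modulo the groups, being a model is a finite list of conditions, which Lemma 3 can verify. Lemma 2 gives maps $h:P'\to P$ and $k:P\to P'$.

If $x\in R_v$ is fixed by $g\neq 1$, then $h(x)$ is the unique fixed point of $\theta(g)$ in $W_v$. So $h$ and $k$ are computable at periodic points.

Check that $kh$ and $hk$ fix the periodic points on the side leaves of the boxes. There are finitely many orbits of these points. If the check succeeds, both compositions preserve every side leaf and so fix a dense set of crossings. Thus $k=h^{-1}$, and $h$ is a realization.

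Conversely, every realization $h$ arises in this way, with $W_v=h(R_v)$. ∎

Reversing one flow, we can also enumerate the weak realizations that exchange the foliations.

**Proposition 5.** There is a procedure that halts exactly when $\theta$ is not weakly realized.

*Proof.* Fix a stable ray at a periodic point. The cyclic order on its $G$-orbit defines an Euler cocycle $c:G^2\to\{0,1\}$, computable by Lemma 3. The endpoint map is monotone and equivariant, so $c$ represents the integral bounded Euler class of the action on $S$. Define $c'$ similarly.

If $c'\mp\theta^*c=\delta b$ with $b$ bounded, then $|b(g^2)-2b(g)|\le2$, which forces $|b|\le2$. By compactness of $\{-2,\dots,2\}^{G'}$, the non-existence of $b$ is witnessed by finitely many equations.

Search in parallel for:

1. such a witness for each of the two signs;
2. an element that has a fixed point in one plane, while a power of the corresponding element has a ladder in the other.

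Either outcome excludes a weak realization. Suppose neither occurs. Then the bounded Euler classes agree up to sign. By Ghys [Gh], this class vanishes exactly when there is a global fixed point, and minimal actions with equal classes are conjugate.

An $\mathbb R$-covered plane has a finite orbit on its circle, while a non-$\mathbb R$-covered one does not. Restricting the classes to finite-index subgroups shows that both planes are $\mathbb R$-covered or neither is.

If neither is, (F6) gives a weak realization. If both are trivial, every isomorphism between the groups $\mathbb Z^2\rtimes\mathbb Z$ is induced by an affine map preserving the pair of eigendirections.

Otherwise both are skew, by (F4). An element without a fixed point then translates the leaf space $\mathbb R$. A high power of it has a ladder, built from three consecutive corners of any periodic chain of lozenges. Since search 2 fails, (F7) applies. ∎

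*Proof of Theorem B.* Run Propositions 4 and 5 in parallel. The only inconclusive outcome is a weak realization exchanging the foliations. In that case $\theta$ is realized exactly when the identity of $G$ has a weak realization exchanging the foliations.

Such a map commutes with $G$. By (F2), it cannot exist if some nontrivial element has a unique fixed point. This happens when $P$ is trivial, when $P$ is non-$\mathbb R$-covered, and when $P$ is skew and some element reverses the leaf space. In the remaining case $(x,y)\mapsto(y,x+1)$ is such a map.

So the map fails to exist exactly when $G$ is virtually solvable or the bounded Euler class is nonzero. Both conditions can be detected, the second as in Proposition 5. Existence is detected by Proposition 4. ∎

## 5. Building self-equivalences on the circle

In §§5–6, $P$ is not trivial.

### 5.1 Sectors

Let $A,C,\Pi$ be as in (F8). At a corner, the two lozenges of $C$ divide the rays into a left group and a right group. Each group, with the quadrants between its rays and without the corner, is a *sector*. A sector may be a single ray. Its *arc* is the closed arc of $S$ that it spans.

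The orbits of a sector lie in one half of $\widetilde M\setminus\Pi$. By (F8), the two sectors at a corner belong to opposite halves. So do consecutive left sectors, and consecutive right sectors.

A periodic orbit whose stabilizer meets $A$ trivially goes infinitely far from $\Pi$ in both time directions. We say that it *escapes*. Orbits on a leaf are asymptotic, so we have:

**(∗)** If a periodic point escapes forward into one half, its stable leaf meets no sector belonging to the other half. The same holds for backward escape and unstable leaves.

Call $C$ *axial* if it is not scalloped. At a corner where the lozenges do not share an unstable side, the stable leaf separates the two tails of $C$, and symmetrically. An axial string has corners of both kinds, recurring periodically. So every $t\in A$ with nonzero shift has a power with a ladder.

The half-planes of that ladder shrink to one point of $S$, since endpoints of leaves are dense and each leaf has bounded height. Thus an axial string has two *ends* $\omega^\pm\in S$. They are not endpoints of rays, and the sector arcs cover $S\setminus\{\omega^\pm\}$. The elements of $A$ with periodic points are those with zero shift. Consequently $C$ is the unique string of $A$.

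### 5.2 Gluing

Suppose the JSJ decomposition is nontrivial, and let $\mathcal T$ be its Bass–Serre tree. Write $G_v$ and $A_e$ for vertex and edge groups, and $E(v)$ for the oriented edges leaving $v$. Choose strings $C_e$ and planes $\Pi_e$ equivariantly.

The plane $\Pi_e$ is at finite Hausdorff distance from the lifted JSJ torus, and both separate the two ends of $\widetilde M/A_e$. So the orientation of $e$ distinguishes a *near* half and a *far* half.

Choose a $G$-orbit $X$ of periodic points whose stabilizers meet all edge groups trivially. If $P$ is non-$\mathbb R$-covered, take non-corner points. If $P$ is skew, avoid the finitely many orbits of corners of the $C_e$.

Let $S_e\subset S$ be the closure of the set of endpoints of stable leaves of those $x\in X$ that escape forward into the far half of $e$. Put $F_e=S_e\cap S_{\bar e}$. These sets have the following properties.

- Each $S_e$ is nonempty, because each half-tree contains a translate of any vertex or end of $\mathcal T$.
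- If $e_1$ lies beyond $e$ and points away from it, then $S_{e_1}\subset S_e$.
- By minimality, $S_e\cup S_{\bar e}=S$.
- The set $\Xi=\bigcup_eF_e$ is dense. Indeed, $F_e$ is nonempty by connectedness, and in the skew case it meets both boundary lines.

By (∗), the interiors of far arcs miss $S_{\bar e}$, and the interiors of near arcs miss $S_e$. If $C_e$ is axial, it follows that elements with zero shift fix $F_e$ pointwise.

If $C_e$ is scalloped, the sectors behind any one boundary family of $\Omega$ all belong to the same half. Every stable ray through a point of $X$ eventually lies in one of these sectors. So $F_e$ is contained in the four points of (F8), and a finite-index subgroup of $A_e$ fixes it pointwise.

A *local automorphism at $v$* consists of $\alpha\in\operatorname{Aut}(G_v)$ and elements $k_e\in G_v$, for $e\in E(v)$, with
$$k_{ge}=\alpha(g)k_eg^{-1}\qquad(g\in G_v).$$
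This is the usual data for an automorphism $\hat\alpha$ of the graph of groups. It extends $\alpha$ and acts by conjugation on the vertex groups not conjugate to $G_v$. The *Dehn twist* by $z\in A_e$ is the case $\alpha=\mathrm{id}$, $k_{ge}=gzg^{-1}$, with the other $k$'s trivial.

**Proposition 6.** Suppose an orientation-preserving homeomorphism $\psi$ of $S$ equals $k_e$ on $S_e$ for every $e\in E(v)$. Then $\hat\alpha$ has a weak realization equal to $k_e$ on $F_e$ for these edges.

*Proof.* The normal form in a graph of groups gives elements $m_e=m_{\bar e}\in G$, for all edges of $\mathcal T$, such that:

- $m_{ge}=\hat\alpha(g)m_eg^{-1}$;
- $m_e=k_e$ on $E(v)$;
- $m_e$ is constant on $E(u)$ for $u\notin Gv$.

The automorphism of $\mathcal T$ induced by $\hat\alpha$ is $e\mapsto m_ee$.

For each vertex $u$ there is an orientation-preserving homeomorphism $\psi_u$ equal to $m_e$ on $S_e$ for all $e\in E(u)$. For $u=gv$ take $\hat\alpha(g)\psi g^{-1}$. Otherwise take the constant value of $m_e$.

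We claim that for every finite subtree $U$ there is an orientation-preserving homeomorphism $\Psi_U$ equal to $m_e$ on $S_e$ for edges leaving $U$, and equal to $m_e$ on $F_e$ for edges in $U$.

To add a vertex $u$ across an edge $e$, use $\Psi_U\,m_e^{-1}\psi_u$. The factor $m_e^{-1}\psi_u$ is the identity on $S_{\bar e}$, so the required old values persist. For $e_1\in E(u)\setminus\{\bar e\}$, this factor sends $S_{e_1}$ by $m_e^{-1}m_{e_1}$ onto some $S_{e_2}$ with $e_2\in E(u)\setminus\{\bar e\}$. Since $S_{e_2}\subset S_e$, the composite equals $m_{e_1}$ on $S_{e_1}$. This proves the claim.

Hence the rule $\Psi=m_e$ on $F_e$ defines an $\hat\alpha$-equivariant bijection of $\Xi$ preserving cyclic order. It extends to a homeomorphism of $S$.

If $P$ is non-$\mathbb R$-covered, apply (F6). If $P$ is skew, all sectors are quadrants, so the endpoints of the corner leaves of $C_e$ lie in $F_e$. Thus $\Psi$ permutes the endpoint pairs of the corner leaves. These leaves are dense by transitivity. By (F5), $\Psi$ extends to $P$, and the extension is equivariant by uniqueness. ∎

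**Corollary 7.** If each $k_e$ lies in $A_e$ and fixes $F_e$ pointwise, then $\hat\alpha$ is weakly realized.

*Proof.* The open sets $S\setminus S_{\bar e}$, for $e\in E(v)$, are disjoint. The element $k_e$ preserves each component of $S\setminus S_{\bar e}$. Let $\psi$ equal $k_e$ on this set and the identity elsewhere. ∎

## 6. Pieces whose strings share an end

### 6.1 Pairs of strings

**Lemma 8.** Let a periodic point $z$ lie in the interior of a sector $Q$, at a corner $c$, of an axial string $C$. At most two rays of $z$ meet $C$. If two consecutive rays do, then $Q$ is a quadrant, $z$ and $c$ are opposite corners of a rectangle, and the quadrant of $z$ containing $c$ has no lozenge at $z$.

*Proof.* A ray meeting $C$ crosses one of the two boundary rays of $Q$. Each boundary ray is crossed by at most one ray of $z$. Two consecutive rays therefore give a four-sided polygon, hence a rectangle.

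If that quadrant of $z$ had a lozenge, the lozenge would contain $c$. The lozenges of $C$ at $c$ would then contradict (F3). ∎

Call two axial strings $C,D$ *apart* if each has a designated *inner* half into which all corners of the other escape, both forward and backward. Sectors are called inner or *outer* accordingly.

A corner of $D$ is then not in a lozenge of $C$, since its orbit begins and ends in the same half. By (∗) it is interior to an inner sector of $C$, and its leaves avoid the outer sectors.

A lozenge of $D$ meeting an outer sector of $C$ would therefore contain that sector. Its closure would contain a corner of $C$, which is impossible. We conclude:

**(∗∗)** Each string avoids the outer sectors of the other. An outer sector of either string, together with its corner, lies in one inner sector of the other.

**Lemma 9.** Suppose $C,D$ are apart and have a common end. Orient both towards it.

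(a) Every inner sector is a ray or a quadrant. In the second case call its corner $c$ *essential* and denote the quadrant by $Q(c)$. Essential corners exist, and $Q(c)$ has no lozenge at $c$.

(b) Every essential corner $c$ near the common end has a unique *partner* $c^*$ on the other string, with $c\in Q(c^*)$ and $c^*\in Q(c)$. Partnership is an order-preserving bijection between tails. If both ends are common, it is a bijection between all the essential corners.

(c) Partners have their inner quadrants on opposite sides. Along each string, inner quadrants are alternately left and right.

*Proof.* Let $c$ be a corner of $C$ near the common end, or any corner if both ends are common. An inner ray and an outer ray at $c$ form a line separating the two tails of $C$. The string $D$ has points on both sides of this line. By (∗∗) it crosses the inner ray.

So $D$ meets every inner ray at $c$. Lemma 8 gives the description of inner sectors and the partner of each essential corner. Periodicity extends (a) to the whole string. If no corner were essential, consecutive lozenges would share sides of one foliation, and $C$ would be scalloped.

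For partners $c,c^*$, form a line from an outer ray at $c$, a diagonal of their rectangle, and an outer ray at $c^*$. Each string crosses this line once, at its own corner, in the same direction. The rectangles of other partners avoid the line. So partnership preserves order. Also, the diagonal lies to the left of one string and to the right of the other.

Suppose two consecutive essential corners of $C$ near the end both had left inner quadrants. Their partners would be consecutive, with right inner quadrants. The left arc of $D$ between the partners' outer arcs would then be covered by outer arcs. By (∗∗), it would run between the arcs of the two quadrants of $C$. It would thus contain an outer arc of $C$, contradicting (∗∗). The case of two right quadrants is symmetric, and periodicity gives (c). ∎

A Seifert piece with hyperbolic base and fibre $f$ is *periodic* if a nontrivial power of $f$ fixes a point of $P$. Otherwise it is *free*.

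At a hyperbolic or free Seifert vertex, distinct edge groups intersect in $1$ or $\langle f\rangle$. So any two axial strings of edges at that vertex are apart, with the near halves as inner halves.

### 6.2 One common end forces two

**Proposition 10.** Let $v$ be hyperbolic. Suppose $G_v$ fixes an end $\omega$ of an axial string at $v$. Then all strings at $v$ are axial and have the same two ends.

*Proof.* The skew case is immediate, so assume $P$ is non-$\mathbb R$-covered.

The fixed points of a scalloped edge group lie in the closure of $\Omega$. That region has bounded $d$-diameter, so it does not accumulate at $\omega$. Thus all strings at $v$ are axial and end at $\omega$, and Lemma 9 applies to them. Below, a *closed* outer sector includes its corner.

*Step 1. Every singular point or pivot in a tree $\mathcal G(g)$ lies in a closed outer sector of some string at $v$.*

Otherwise, by (F3), such a point $z$ is interior to an inner sector of every string at $v$. Let $\rho$ be an unstable ray of $z$. By (F6), a non-corner periodic stable leaf crosses $\rho$ at some point $p$.

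No nontrivial element stabilizing that leaf fixes $\omega$, so none lies in $G_v$. The forward orbit of $p$ therefore leaves every bounded neighbourhood of the lifted piece. It enters the far half of some $e\in E(v)$. Thus $p$ lies in a lozenge or an outer sector of $C_e$, and $\rho$ meets $C_e$. The same argument applies to stable rays.

Each string meets the quadrant $Z_0$ of $z$ containing $\omega$, and meets at most two rays of $z$. Since every ray is met by some string, $z$ has only four rays. Moreover, for each quadrant adjacent to $Z_0$, some string meets both of its boundary rays. By Lemma 8, neither of these quadrants has a lozenge at $z$. So $z$ is neither singular nor a pivot.

*Step 2. For a string $D$ at $v$, the unstable leaves separating its ends form an embedded line $\lambda(D)$ in the leaf space.*

Between consecutive essential corners there is an odd number of lozenges, by Lemma 9(c), and these share their inner sides. If the shared sides are unstable, each lozenge contributes an interval of leaves between its corner leaves. If they are stable, one interval of unstable leaves crosses the whole run. Because the number is odd, that interval joins the leaves of the two essential corners. These intervals concatenate to give $\lambda(D)$.

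*Step 3.* Suppose two strings $C,C^*$ at $v$ have different second ends. The lines $\lambda(C)$ and $\lambda(C^*)$ share a proper ray towards $\omega$. Let $u,u^*$ be its initial leaves in the two lines.

If $u=u^*$, this leaf separates the three ends from one another, so it is singular. By Step 1 its singular point lies in a closed outer sector $O$. At most one ray of $u$ leaves $O$. Indeed, the corner of $O$ has at most one inner unstable ray, and $u$ meets the corner's stable leaf at most once. Hence all but two components of $P\setminus u$ lie in $O$. Then $C$ or $C^*$ enters the interior of $O$, contradicting (∗∗).

So $u\neq u^*$, and they are non-separated. Their periodic points $x,x^*$ lie in a tree $\mathcal G(g)$ containing a pivot $y$. By Step 1, $y$ lies in a closed outer sector of a string $D=C_e$ at $v$.

The points $x,x^*$ also lie in closed outer sectors of $D$. If $\langle g\rangle\cap A_e=1$, their orbits stay within bounded distance of that of $y$, so they escape into the outer half in both directions. Otherwise $D\subset\mathcal G(g)$, and this tree enters no inner quadrant, by Lemma 9(a).

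The leaf $u$ separates the ends of $C$, so by (∗∗) it is not contained in a closed outer sector of $D$. It leaves its sector either along an inner ray or across a single lozenge. In both cases it separates the ends of $D$. The same holds for $u^*$. Thus $\lambda(D)$ contains two non-separated leaves, contradicting Step 2. ∎

**Lemma 11.** At a free Seifert vertex, all strings are axial and have the same two ends.

*Proof.* Suppose $C_e$ is scalloped. The fibre shifts both strings of $\Omega$, so its periodic points in $S$ are the four points of (F8). Since $\langle f\rangle$ is normal, a finite-index subgroup of $G_v$ fixes these points and preserves $S_e$.

Take $g$ in this subgroup with $ge\ne e$. Then $S_e=S_{ge}\subset S_{\bar e}$. This is impossible, because $S_e\setminus S_{\bar e}$ contains the interior of a nondegenerate far arc.

So every $C_e$ is axial, and its ends are the two fixed points of $f$. ∎

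### 6.3 Symmetries when both ends are common

For a Seifert vertex with hyperbolic base, put $\bar G_v=G_v/\langle f\rangle$. Let $\operatorname{Mod}_v\le\operatorname{Out}(\bar G_v)$ be the subgroup preserving each conjugacy class of peripheral subgroups.

**Proposition 12.** Let $v$ be hyperbolic or free Seifert, with all strings axial and having the same two ends.

(a) If $G_v$ fixes both ends, there is a local automorphism $(\mathrm{id},(k_e))$, with each $k_e\in A_e$ of nonzero shift, that has a realization equal to $k_e$ on the corners of $C_e$.

(b) If $v$ is free Seifert, the realized local automorphisms at $v$ induce a finite-index subgroup of $\operatorname{Mod}_v$.

*Proof.* The two ends cut $S$ into a left line and a right line. The *gaps* of a string are the open arcs of its inner quadrants. Its *blocks* are the components of the complement of the gaps in the two lines.

By Lemma 9(c), each block contains the outer arc of exactly one essential corner $c$; call it $B(c)$. By (∗∗), $B(c)$ lies in the closed gap of each partner of $c$. It does not contain an endpoint of that gap. Otherwise a nontrivial element fixing the partner's string would carry it to an overlapping block of a third string.

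So all blocks at $v$ are disjoint, and on each line the blocks of any two strings alternate. Their union is dense, since it contains $\Xi$ apart from the two ends.

We now have a criterion. Suppose $(\alpha,(k_e))$ is a local automorphism, and the permutation acting by $k_e$ on the blocks of $C_e$ preserves cyclic order. It extends to a homeomorphism $\psi$, so Proposition 6 gives a weak realization $h$. The map $k_e^{-1}h$ commutes with $A_e$, so it shifts $C_e$. It fixes the endpoints of the blocks, which lie in $F_e$, so the shift is zero. Thus $h=k_e$ on the corners of $C_e$.

Let $\eta$ send each essential corner to the next one on its string, and let it act on blocks accordingly. For blocks of different strings on one line, $B(y)$ precedes $B(x)$ exactly when the partner of $y$ on the string of $x$ precedes $x$. By Lemma 9(b), $\eta$ preserves partnership. Hence it exchanges left and right blocks and preserves their order towards the upper end.

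(a) Choose $N>0$ so that $\eta^{2N}$ agrees on each $C_e$ with some $k_e\in A_e$. Since $G_v$ commutes with $\eta$, the $k_e$ can be chosen equivariantly. Apply the criterion, and square the result to preserve each foliation.

(b) The left blocks modulo $\eta^2$ give a cyclic order on $E(v)$. The set $E(v)$ is also the set of cusps of $\bar G_v$ in $\partial\mathbb H^2$, for a finite-area structure on the base. We claim the two cyclic orders agree up to reversal.

Take cusps $e_1,e_2,e_3,e_4$ in geometric order. Choose $g\in G_v$ projecting to an orientation-preserving hyperbolic isometry whose axis separates $\{e_1,e_2\}$ from $\{e_3,e_4\}$. A power of $f$ has a ladder, so the string $D$ of $\langle g,f\rangle$ is axial and has the common ends.

The string $D$ is apart from each $C_{e_i}$. One of its halves is inner for $i=1,2$, and the other for $i=3,4$. By Lemma 9, each gap of $D$ for the first choice contains exactly one block of $C_{e_1}$, one of $C_{e_2}$, and none of $C_{e_3}$ or $C_{e_4}$. So $e_1,e_2$ are adjacent among the four in the block order. The same holds for $e_2,e_3$, which proves the claim.

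The group $G_v$ acts faithfully on essential corners, and $f$ acts as $\eta^{2k}$ with $k\ne0$. So $G_v$ has index $|k|$ in $\hat G=\langle G_v,\eta^2\rangle$.

A peripheral-preserving automorphism $\mu$ of $\bar G_v$ is induced by a homeomorphism of $\partial\mathbb H^2$. Suppose this homeomorphism preserves orientation. Then its action on $E(v)$ lifts to an order automorphism $\tilde\mu$ of the left blocks commuting with $\eta^2$. Extend $\tilde\mu$ to all blocks so that it commutes with $\eta$.

An element of $G_v$ exchanges the ends exactly when it reverses the cyclic order on $E(v)$. Hence, if $g_1\in G_v$ lies over $\mu(\bar g)$, then $g_1^{-1}\tilde\mu g\tilde\mu^{-1}$ preserves each string and the ordered set of left blocks. It is therefore a power of $\eta^2$. So $\tilde\mu$ normalises $\hat G$.

The finitely generated group $\hat G$ has finitely many subgroups of index $|k|$. There are also finitely many $G_v$-orbits of essential corners equipped with a direction along their string. So a finite-index subgroup of the lifts $\tilde\mu$ normalises $G_v$ and preserves each of these orbits.

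Such a lift defines $\alpha\in\operatorname{Aut}(G_v)$, and agrees on the essential corners of $C_e$ with some $k_e\in G_v$. The automorphism $a\mapsto k_e^{-1}\alpha(a)k_e$ of $A_e$ preserves shifts and $\langle f\rangle$. It is trivial on $A_e/\langle f\rangle$, because it preserves the cyclic order of cusps. Since $f$ has nonzero shift, it is the identity.

Choosing the $k_e$ on orbit representatives therefore gives a local automorphism, to which the criterion applies. Passing from weak realizations to realizations costs index at most two. ∎

Part (b) also holds when $M$ itself is Seifert. By (F4), $P$ is then skew. Let $\tau$ be the unit translation of its leaf space. The circle $\mathbb R/\langle\tau\rangle$ is the Gromov boundary of $\bar G$, and $G$ has finite index in $\langle G,\tau\rangle$. Automorphisms of $\bar G$ lift to homeomorphisms of $\mathbb R$ normalising $\langle G,\tau\rangle$ and $\langle\tau\rangle$. These act on the strip, and a finite-index subgroup of them normalises $G$.

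## 7. Proof of Theorem A

If either group is virtually solvable, the flows are equivalent exactly when both are suspensions with monodromies conjugate in $GL_2(\mathbb Z)$. The direction of suspension is read from any periodic code, and conjugacy is decidable. Assume from now on that neither group is virtually solvable.

The JSJ pieces are hyperbolic, Seifert with hyperbolic base, or twisted $I$-bundles over the Klein bottle. We call the last kind *Klein pieces* and reserve "Seifert" for the second. A trivial decomposition is a graph with one vertex.

### 7.1 Certificates

For the target flow, search for the following finite data, for representatives of the edges and vertices.

For each edge, one of:

- **(E1)** A finite-index subgroup of $A_e$ whose Dehn twists are realized.
- **(E2)** A nontrivial $a\in A_e$ with a fixed point and a realized Dehn twist, together with a ladder for some $t\in A_e$.

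For each vertex incident to an (E2) edge, one of:

- **(V1)** Ladders $(t,H)$ and $(t^{-1},H^-)$ with $t\in G_v$, and elements $g,g^-\in G_v$ such that $gH\cap H=\emptyset$ and $g^-H^-\cap H^-=\emptyset$.
- **(V2)** A local automorphism $(\mathrm{id},(k_e))$ with $k_e\in A_e$, a realization $\sigma$ of it, periodic points $x_e$ with $\sigma x_e=k_ex_e$, and a ladder for one $k_e$.

For each Seifert vertex, one of:

- **(S1)** A fixed point of a nontrivial power of $f$, a $G_v$-invariant cocompact subtree $T\subset\mathcal G(f)$, and an integer $N>0$ such that the vertical twists in $N\Lambda$ are realized.
- **(S2)** A ladder for a power of $f$, and realized local automorphisms generating a finite-index subgroup of $\operatorname{Mod}_v$, together with a finite set meeting every coset.

Here $\Lambda$ is the group of cocycles $\lambda\in Z^1(\bar G_v;\langle f\rangle)$ vanishing on the peripheral subgroups. Its *vertical twists* are given by $\alpha(g)=f^{\lambda(g)}g$, with $k_e=1$ on the representative edges.

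All these data can be verified using Lemma 3 and Proposition 4. The subtree $T$ is specified by paths from one vertex to its translates under generators. Finite index in (S2) is witnessed by a finite set containing the identity and closed under the generators of $\operatorname{Mod}_v$ and their inverses, modulo the subgroup.

**Lemma 13.** The search terminates.

*Proof.* By §5.2 and Corollary 7, after taking powers, scalloped edges have (E1) and axial edges have (E2). At a periodic Seifert vertex, a power of $f$ fixes every $F_e$ pointwise, so Corollary 7 gives (S1). A free Seifert vertex has (S2), by Lemma 11 and Proposition 12(b), or by the closed case following it.

Let $v$ meet an axial edge $e$. If $G_v$ fixes neither end of $C_e$, small half-planes at the ends give (V1). Suppose it fixes an end.

- If $v$ is hyperbolic or free Seifert, Proposition 10 or Lemma 11 shows that it fixes both. Proposition 12(a), after taking a power, gives (V2).
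- If $v$ is a Klein vertex, $G_v$ normalises $A_e$ and acts on $C_e$ by shifts. The shift homomorphism is nonzero on the centre. A suitable central element serves as both $\sigma$ and $k_e$ in (V2).
- The vertex cannot be periodic Seifert. If it were, take $g\in G_v\setminus A_e$. The lines $C_e$ and $gC_e$ in $\mathcal G(f)$ would share a ray, since a tail leaving $C_e$ stays in one sector. Vertex stabilizers are finite modulo $\langle f\rangle$. So two distinct peripheral subgroups of $\bar G_v$ would have infinite intersection, which is impossible. ∎

### 7.2 A finite list of isomorphisms

We compute a finite list of isomorphisms $G'\to G$ such that, if the flows are equivalent, one member is realized. Theorem B then finishes the proof. In this section, "bounded" means bounded by a computable number.

Suppose $h:P'\to P$ realizes $\theta$. Then $\theta$ induces an isomorphism of the JSJ graphs. There are finitely many of these, and we treat each separately.

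Choose representative vertex groups $G'_v$ and $G_v$. For each $v$ choose $h_v\in Gh$ conjugating $G'_v$ to $G_v$, and let $\theta_v:G'_v\to G_v$ be this conjugation.

For an oriented edge $e$ of the graph from $v$ to $w$, choose a lift in $\mathcal T'$ starting at the representative of $v$. Choose $s_e\in G'$ carrying the representative of $w$ to its endpoint. Make these choices so that $s_{\bar e}=s_e^{-1}$, and put
$$b_e=h_vs_eh_w^{-1}\in G.$$
The data $(\theta_v,b_e)$ determine $\theta$ up to conjugacy. Given $\theta_v$ and $\theta_w$, the element $b_e$ must carry one specified edge of $\mathcal T$ to another, up to two choices at a Klein vertex. So it lies in one of finitely many computable cosets of an edge group. We also write $e$ for the image in $E(v)$ of the chosen lift.

We may change each $h_v$ by an element of $G_v$. We may also compose $h$ with the realization of a local automorphism $(\alpha,(k_e))$ at $v$. This replaces $\theta_v$ by $\alpha\theta_v$ and leaves the other $\theta_w$ unchanged. It multiplies $b_e$ on the left by $k_e$ for edges leaving $v$, and on the right by $k_{\bar e}^{-1}$ for edges entering $v$.

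Fix rational points $o'\in P'$ and $o\in P$, and put $p_v=h_v(o')$. For every $g\in G'_v$,
$$d(p_v,\theta_v(g)p_v)=d(o',go'),\tag{1}$$
and we can compute an upper bound for the right side.

**Step 1. Each $\theta_v$ can be put in a finite computable list.**

For hyperbolic and Klein vertices this holds modulo inner automorphisms.

*Suppose $v$ has (S2).* Using the certified local automorphisms, put the induced map $\bar\theta_v$ on base groups in a finite list. Since $\theta_v(f')=f^{\pm1}$, equation (1) and (L2) put $p_v$ at bounded distance from $\langle f\rangle o$. Changing $h_v$ by a power of $f$ makes $d(p_v,o)$ bounded and preserves $\bar\theta_v$.

For generators $g_i$ of $G'_v$ we have $\theta_v(g_i)=f^{n_i}y_i$, with known $y_i$. Now (1) and (L1) bound the $n_i$.

*Suppose $v$ has (S1).* By Lemma 13 for the source flow, a power of $f'$ has a fixed point or a ladder, and we can find which. In the second case, discard this graph isomorphism.

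In the first case, find a vertex $x'\in\mathcal G(f')$ and a bound $K$ for its tree distances to the points $g_ix'$. The projection of $h_v(x')$ to $T$ is moved at most $K$ by each $\theta_v(g_i)$. After changing $h_v$ by $G_v$, this projection is one of finitely many known vertices. The tree $T$ is locally finite, and its vertex stabilizers are computable and finite modulo $\langle f\rangle$. So $\bar\theta_v$ lies in a finite computable list.

Given $\bar\theta_v$ and the sign of $\theta_v(f')$, the possible lifts differ by cocycles. Their matrices on the boundary tori lie in finite computable sets. Indeed, if the neighbouring piece is hyperbolic or Klein, this follows from its list. If it is Seifert, the matrix must match two distinct fibre slopes.

Linear algebra over $\mathbb Z$ now gives finitely many cosets of $\Lambda$, and hence of $N\Lambda$. The certified vertical twists reduce $\theta_v$ to a finite list.

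These normalisations do not interfere with one another. Fix one choice of all the $\theta_v$.

**Step 2. For each (E2) edge, $d(o,b_eo)$ can be made bounded.**

By (1), $d(p_v,gp_v)$ is now bounded for each specified $g\in G_v$.

If $v$ has (V1), then (L2) puts $p_v$ near some $t^no$. Applying (L3) to the two ladders bounds $n$ above and below. Thus $d(p_v,o)$ is bounded. In this case put $n_v=0$, $k_e=1$ and $x_e=o$.

If $v$ has (V2), then $\sigma$ commutes with $G_v$. Extend the points $x_e$ to the other edges at $v$ by translation. Then $\sigma^nx_e=k_e^nx_e$ for all $n$. By (L2), $p_v$ is near $\sigma^{n_v}x_e$ for some integer $n_v$ and one edge $e$. Since $\sigma$ is an isometry, $p_v$ is at bounded distance from $k_e^{n_v}x_e$ for each of the finitely many edges under consideration.

For an (E2) edge from $v$ to $w$, the point $b_ep_w=h_v(s_eo')$ is at bounded distance from $p_v$. Therefore
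$$k_e^{-n_v}\,b_e\,k_{\bar e}^{\,n_w}$$
moves $o$ a bounded distance. Compose $h$, at every (V2) vertex, with the $(-n_v)$-th power of its certified automorphism. The displayed element is the new $b_e$, and the $\theta_v$ are unchanged.

**Step 3. Each $b_e$ can be put in a finite computable list.**

Write $b_e=zb_e^0$, with $z\in A_e$ and $b_e^0$ known. In case (E1), realized Dehn twists reduce $z$ to finitely many values.

In case (E2), let $x$ be the fixed point of $a$. By Step 2, $d(x,zx)$ is bounded. By (L1), $\langle a,t\rangle$ has finite index in $A_e$. Write $z=t^nz_0a^j$, with $z_0$ in a finite set. Then $zx=t^nz_0x$, so (L1) bounds $n$. Dehn twists by $a$ make $j=0$.

We have obtained finitely many candidates $(\theta_v,b_e)$. Keep those that define isomorphisms of the graphs of groups; this is checked using the word and membership problems and the fact that the vertex groups are Hopfian. If the flows are equivalent, one of these isomorphisms is realized. Apply Theorem B to each. This proves Theorem A. ∎
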